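\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Ne}{\mathcal N}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Surface subgroups in variable curvature]{Surface subgroups of pinched negatively curved manifolds of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the fundamental group of a closed Riemannian $n$-manifold with sectional curvature in $[-b^2,-1]$, $b\ge 2$, contains a quasiconvex surface subgroup once $n$ exceeds a fixed power of $b$. The metric need not be close to a locally symmetric one. The surface is glued at random from small hexagons, and concentration of measure takes the place of mixing.
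\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed Riemannian manifold of negative sectional curvature. Gromov's surface subgroup question asks in this case whether $\pi_1(M)$ contains the fundamental group of a closed surface of genus at least $2$. The answer is known to be yes when $M$ is locally symmetric. We show that it is yes for every pinching constant, provided that the dimension is large. Our main result is the following.

\begin{theorem}\label{thm-main}
There is a universal constant $A$ with the following property. Let $b\ge 2$, and let $M$ be a closed Riemannian manifold of dimension $n\ge b^A$ whose sectional curvatures lie in $[-b^2,-1]$. Then $\pi_1(M)$ has a quasiconvex subgroup isomorphic to the fundamental group of a closed orientable surface of genus at least $2$. Moreover, every nontrivial element of $\pi_1(M)$ has a positive power in such a subgroup.
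\end{theorem}

Thus the permitted pinching tends to infinity with the dimension.

\begin{corollary}
There are $\alpha>0$ and $n_0$ such that every closed manifold of dimension $n\ge n_0$ with sectional curvatures in $[-n^\alpha,-1]$ has a quasiconvex surface subgroup. In particular this holds for all closed quarter-pinched negatively curved manifolds of dimension at least $n_0$.
\end{corollary}

\begin{proof}
Take $\alpha=2/A$, $n_0=2^A$ and $b=n^{1/A}$.
\end{proof}

Kahn and Markovic found surface subgroups in closed hyperbolic 3-manifolds by gluing immersed pants \cite{km1}. They then proved the Ehrenpreis conjecture by correcting the imbalance in such a collection of pants \cite{km2}. The use of pants, and the reduction of the gluing to linear equations, go back to Bowen \cite{bowen}. Hamenst\"adt \cite{ham} and Kahn and Rao \cite{kr} treated the remaining closed locally symmetric manifolds of negative curvature; see \cite{klm,kw,ly} for other lattices. These arguments rely on an ambient Lie group, and Hamenst\"adt explicitly left open the case of variable curvature.

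Outside Lie groups, surface subgroups were found by Calegari and Walker in random groups \cite{cw}, and by Wilton in one-ended hyperbolic graphs of free groups with cyclic edge groups \cite{wilton}. From \cite{cw} we take the plan of building a fatgraph with prescribed boundary. Wide collars are familiar from combination theorems such as \cite{bc}. The local lemma for random bijections comes from \cite{es,ls}, and Cai \cite{cai} has applied the local lemma to gluings of pants with large systole.

Theorem \ref{thm-main} does not settle the question for all negatively curved manifolds. The constant $A$ is large, and in a fixed dimension $n\ge4$ no single pinching constant suffices for all such manifolds \cite{gt}.

\subsection*{Outline} In variable curvature there need not be any totally geodesic planes for a surface to follow. We make no attempt to keep our surface straight. It turns in a new direction at every step, and in large dimension a new direction is almost orthogonal to any given one.

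We first choose finitely many closed curves, each running at a large distance $W$ from a closed geodesic. They come in pairs, on opposite sides of the same geodesic, and together they are evenly distributed in $M$. We then build a surface whose boundary wraps around these curves, using hexagons of a small size $s$. Joining opposite curves gives a closed surface. Since the two curves of a pair are far apart, the surfaces attached to them can be chosen without regard to each other.

The hexagons must satisfy their gluing equations exactly. We choose half of a hexagon at random, and obtain the other half by resampling it. The equations then hold by symmetry, and no correction is needed.

The main point is that a chain of random hexagons travels away from where it began. Negative curvature contributes progress of order $s^2$ at each step. We show in the Lens Lemma that the loss caused by the variation of the curvature is much smaller than this. The result is the Contraction Theorem, which says that the Markov operator of a chain has norm exponentially small in $n$. A bound on the norm is what we need, because a chain may also slide along a boundary curve. We have little control over that motion, but its operator has norm at most one. Finally, the local lemma gives a gluing with no bad chain of bounded length, and hyperbolicity does the rest.

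\subsection*{A word on notation} We let $X$ be the universal cover of $M$ and $\Gamma=\pi_1(M)$. The letters $C$ and $c$ stand for positive universal constants, which may change from line to line. In particular they do not depend on $n$ or $b$. A number is \emph{moderate} if it depends only on $b$ and lies between $b^{-C}$ and $b^C$. Only finitely many moderate numbers occur. We choose $A$ last, so that $n/\log n$ is larger than all of them.

\section{Constructing a closed surface}

\subsection{The parameters} Sections \ref{sec-lens} and \ref{sec-end} supply moderate numbers $s<1/100$, $\beta\le 1$ and $J_0\ge 2$, which do not depend on the choices made here. Put $\delta=s/n$ and $\eta=1/(1000b)$. Choose a moderate $W$ so large that
\begin{equation}\label{eq-W}
W\ge 20J_0,\qquad r_0:=\frac{\beta W}{40}\ge C_0b,\qquad \sum_{i\ge1}4e^{9-\beta(W+i)/30}\le\eta,
\end{equation}
where $C_0$ is a large universal constant. Put $\tau=\delta e^{-bW}$ and $K=\lceil 5/\tau\rceil$. Fix a nontrivial $g\in\Gamma$.

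\subsection{Labels} We give $T^1X$ the Sasaki metric. Let $\Lambda$ be the Liouville measure, normalized to project to the volume of $X$.

\begin{lemma}\label{lem-labels}
There is a free $\Gamma$-set $\Omega$ with finitely many orbits, equipped with an equivariant bijection $\omega\mapsto\omega^+$ (the shift), an equivariant involution $\omega\mapsto-\omega$ commuting with the shift, and an equivariant map $\omega\mapsto\xi(\omega)\in T^1_{z(\omega)}X$, such that the following hold.
\begin{enumerate}
\item Along an orbit of the shift, $z(\omega)$ advances on a geodesic (the axis) by equal steps of length between $\tau/2$ and $\tau$. The vectors $\xi(\omega)$ are values of a unit normal field whose covariant derivative has norm at most $1$. The axis of $g$ occurs.
\item We have $\xi(-\omega)=-\xi(\omega)$, and $\omega$ and $-\omega$ lie in different cycles of the shift on $\Omega/\Gamma$.
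\item Let $p(\omega)=\exp(W\xi(\omega))$, and let $\iota(\omega)$ be the unit vector at $p(\omega)$ pointing to $z(\omega)$. For some $\mu>0$, the measure $\mu\sum_\omega\mathrm{Dirac}_{\iota(\omega)}$ can be transported to $\Lambda$ without moving any mass farther than $\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Traverse a closed geodesic an even number of times, so that its length is at least $\pi$. The normal holonomy is the exponential of a skew operator of norm at most $\pi$. Hence there is a closed orthonormal normal framing in which each constant unit vector has covariant derivative at most $1$. Choose such a vector and a starting point, and divide the curve into equal steps. This gives one cycle of $\Omega/\Gamma$. We always include the opposite cycle with it. The set $\Omega$ consists of all lifts.

By Sigmund's theorem \cite{sigmund}, there are closed geodesics that equidistribute to the Liouville measure. Their unit normal bundles then equidistribute as well. Using many starting points and normal vectors, we make the $\xi(\omega)$ as evenly distributed in $T^1M$ as we wish, even after adding one pair of cycles for $g$. The same follows for the $\iota(\omega)$, since the geodesic flow and the flip preserve $\Lambda$.

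Normalize both measures on $T^1M$ to be probability measures. We may assume that their Prokhorov distance is less than $\delta/4$, and less than the Liouville measure of every ball of radius $\delta/4$. For nonempty $E$, either the neighbourhood $\Ne_\delta(E)$ is everything, or $\Ne_\delta(E)\setminus\Ne_{\delta/4}(E)$ contains such a ball. So the discrete measure of $E$ is at most the Liouville measure of $\Ne_\delta(E)$; the measures are $\delta$-equivalent in the sense of \cite{km2}. Strassen's form of the marriage theorem \cite{strassen} gives the transport, which we lift to $T^1X$.
\end{proof}

We call $\omega$ a \emph{label}, $p(\omega)$ its \emph{position} and $z(\omega)$ its \emph{foot}. The Jacobi equation gives
\[
d(p(\omega),p(\omega^+))\le\tau e^{bW}=\delta .
\]

\subsection{Labelled surfaces} A \emph{piece} is a quadruple $(u,v,v',\tilde u)\in\Omega^4$. We use it to label the vertices of a hexagon, in cyclic order, by
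\[
v,\quad u,\quad u^+,\quad v',\quad \tilde u^+,\quad \tilde u ,
\]
and we require the six positions to form a set of diameter at most $1$. The sides $[u,u^+]$ and $[\tilde u,\tilde u^+]$ are the \emph{rims}. The other sides are the \emph{seams}
\[
\mathrm I=(u,v),\quad \mathrm{II}=(u^+,v'),\quad \mathrm{III}=(\tilde u^+,v'),\quad \mathrm{IV}=(\tilde u,v).
\]
The four \emph{corners} of the hexagon are the two rims and the vertices $v$ and $v'$.

We glue seams by the rule $\mathrm I\leftrightarrow\mathrm I$, $\mathrm{II}\leftrightarrow\mathrm{II}$, $\mathrm{III}\leftrightarrow\mathrm{IV}$, always matching the first endpoint of one seam with the second endpoint of the other. Gluing hexagons in this way along a $4$-regular tree gives a simply connected surface, the \emph{sheet}. Its boundary components are the \emph{lines}. A line passes periodically through the corners
\[
[u,u^+],\quad v',\quad [\tilde u,\tilde u^+],\quad v ,
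\]
leaving them across the seams II, III, III, I respectively. So rims and vertex corners alternate. If labels agree across seams, then along a line they advance by the shift, without backtracking.

A \emph{labelled surface} $S$ is obtained from finitely many hexagons, each carrying a $\Gamma$-orbit of pieces, by gluing all seams in pairs according to the rule. Glued seams must carry the same orbit of pairs of labels. The universal cover of a component of $S$ is a sheet, labelled by pieces uniquely up to $\Gamma$. Each boundary circle of $S$ covers a cycle of $\Omega/\Gamma$. We call $S$ \emph{balanced} if all cycles are covered with the same positive total degree.

A \emph{closed labelled surface} $\Sigma$ is obtained from a labelled surface by identifying its boundary circles in pairs, preserving the direction of the shift and matching $\omega$ with $-\omega$. Suppose that $\Sigma$ is connected. Then $\wt\Sigma$ is a tree of sheets. A choice of piece for one hexagon propagates uniquely across all seams and lines. The resulting labelling is equivariant under a homomorphism $\rho:\pi_1(\Sigma)\to\Gamma$.

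\subsection{Galleries} The hexagons of a sheet that touch a line $\ell$ form a bi-infinite geodesic in the tree, the \emph{fan} of $\ell$. The four corners of a hexagon lie on four different lines. If $P$ touches $\ell$, we let $z(P,\ell)$, $\xi(P,\ell)$ and $p(P,\ell)$ be the data of the label at that corner, taking the first label in the case of a rim. We let $p(P)$ be the position of the vertex $v$ of $P$. By the choice of $K$, the feet $z(P,\ell)$ vary by at most $3$ on an interval of at most $K$ hexagons in the fan. The two ends of an interval of more than $K$ hexagons have feet at least $1$ apart.

A \emph{gallery} is a geodesic path $G=(P_0,\dots,P_k)$ of hexagons in a sheet. It is \emph{short} if it meets each fan in at most $K$ hexagons. Its \emph{complexity} $|G|$ is the least number of subgalleries, each lying in a fan, into which it can be cut. Here consecutive subgalleries share a hexagon, and $|G|=0$ if $k=0$.

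Put $Q_0=P_0$, and let $Q_i$ be the last hexagon of $G$ that lies in a common fan with $Q_{i-1}$. We call these the \emph{stops} of $G$. This greedy cutting is optimal, so $Q_{|G|}=P_k$, and the gallery from $Q_i$ to $Q_j$ has complexity $j-i$.

\begin{definition}
A labelled gallery $G=(P_0,\dots,P_k)$ is good if the following hold.
\begin{enumerate}
\item[(G1)] If $|G|\ge 2J_0$, then $d(p(P_0),p(P_k))\ge\beta|G|/2$.
\item[(G2)] Let $\ell$ touch $P_0$ and no other hexagon of $G$. Let $x$ be $p(P_k)$, or $z(P_k,\ell')$ for a line $\ell'\ne\ell$ touching $P_k$. Then $x$ is at distance at least $r_0$ from $z(P_0,\ell)$, in a direction that makes an angle at most $\eta$ with $\xi(P_0,\ell)$.
\end{enumerate}
A labelled surface, closed or not, is $J$-good if all short galleries of complexity at most $J$ in its sheets are good.
\end{definition}

\subsection{A proof of Theorem \ref{thm-main}} We deduce the main theorem from two statements. The first is proved in Section \ref{sec-geom}, and the second occupies the rest of the paper.

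\begin{theorem}\label{thm-geom}
There is a moderate $J$ such that $\rho$ is a quasi-isometric embedding for every connected $J$-good closed labelled surface.
\end{theorem}

\begin{theorem}\label{thm-exists}
For this $J$ there exists a balanced $J$-good labelled surface.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Let $S$ be given by Theorem \ref{thm-exists}. Its components retract to $4$-regular graphs, so they have negative Euler characteristic. Let $d_0$ be a large common multiple of the degrees of the boundary circles over their cycles. Cap each circle of degree $d$ by a disc with a cone point of order $d_0/d$. The resulting orbifolds are hyperbolic, so they have finite manifold covers. Removing the discs, we obtain covers of the components of $S$ in which every boundary circle has degree $d_0$ over its cycle. Take copies of these so that all components of $S$ are covered with the same total degree.

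The new surface is balanced and $J$-good. Opposite cycles are covered by equally many circles, all of degree $d_0$, so we can identify these circles in pairs. Let $\Sigma$ be a component of the result that contains a circle belonging to $g$. By Theorem \ref{thm-geom}, $\rho$ has finite kernel and quasiconvex image. Since $\chi(\Sigma)<0$, the kernel is trivial. After conjugation the image contains a positive power of $g$. If necessary we pass to the orientable double cover.
\end{proof}

\section{Good surfaces are quasiconvex}\label{sec-geom}

\subsection{Preliminary lemmas} We write $(x|x')_z=\frac12(d(z,x)+d(z,x')-d(x,x'))$. This is at most the distance from $z$ to the segment $[x,x']$.

\begin{lemma}\label{lem-hyp} The following hold in $X$.
\begin{enumerate}
\item If $x$ and $x'$ subtend an angle $\theta$ at $z$, then $(x|x')_z\le-\log\sin(\theta/2)$. In particular $(x|x')_z\le1$ if $\theta\ge\pi/3$.
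\item A segment at distance at least $h$ from $z$ subtends an angle at most $4e^{-h}$ at $z$.
\item Suppose that $x_0,\dots,x_k$ satisfy $(x_{i-1}|x_{i+1})_{x_i}\le H$ and $d(x_i,x_{i+1})\ge4H+C$. Then $d(x_0,x_k)\ge\frac12\sum d(x_i,x_{i+1})$ and $(x_0|x_k)_{x_1}\le H+C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (1) and (2) follow by comparison with the hyperbolic plane. There (1) is the formula for the inefficiency of an angle \cite[Section 4]{km2}, and (2) is the formula for the angle of parallelism. For (3), let $C'$ be a four-point hyperbolicity constant for all $\mathrm{CAT}(-1)$ spaces. If $(x_i|x_k)_{x_{i+1}}\le H+C'$, then $(x_{i+1}|x_k)_{x_i}>H+C'$, and so $(x_{i-1}|x_k)_{x_i}\le H+C'$. Descending induction gives both assertions.
\end{proof}

\begin{lemma}[Extension Lemma]\label{lem-ext}
There is a moderate $J$ such that, in a $J$-good surface, every short gallery satisfies (G2) with $2\eta$ in place of $\eta$, and satisfies $d(p(P_0),p(P_k))\ge\beta|G|/4-J$.
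\end{lemma}

\begin{proof}
We may assume that $|G|>J$. Consecutive points $p(Q_i)$ are at most $3W$ apart. By (G1), any $J+1$ consecutive ones form a quasigeodesic whose constants are moderate and independent of $J$. By the quantitative Morse lemma \cite{gs}, an $(L,L')$-quasigeodesic in $X$ is within Hausdorff distance $CL^2(L'+1)$ of the geodesic joining its ends. Hence there is a moderate $H$, independent of $J$, with
\[
(p(Q_h)|p(Q_j))_{p(Q_i)}\le H\qquad\text{for }h\le i\le j\le h+J.
\]

Choose $J$ divisible by $4$ with $\beta J\ge C(H+W)$ for a large $C$. Cut $G$ at stops into blocks of complexity between $J/4$ and $J/2$, and let $x_0,x_1,\dots$ be the points $p(Q_i)$ at the ends of the blocks. Consecutive ones are at least $\beta J/8$ apart. So Lemma \ref{lem-hyp}(3) applies, and with (G1) it gives the distance bound.

It still applies if we replace the first point by $z=z(P_0,\ell)$ and the last by the point $x$ of (G2), since each moves by at most $W+1$. Therefore
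\[
(x_1|x)_z=d(z,x_1)-(z|x)_{x_1}\ge\beta J/8-H-3W-C\ge r_0 .
\]
So $d(z,x)\ge r_0$, and $x_1$ and $x$ subtend an angle at most $4e^{-r_0}\le\eta$ at $z$. We conclude by (G2) for the first block.
\end{proof}

\subsection{A proof of Theorem \ref{thm-geom}} Call two hexagons of $\wt\Sigma$ adjacent if they meet. The group $\pi_1(\Sigma)$ acts properly and cocompactly on the resulting graph, and $P\mapsto p(P)$ is equivariant and Lipschitz. We must bound the graph distance between two hexagons $P$ and $P'$ linearly in terms of $d(p(P),p(P'))$.

Follow the path from $P$ to $P'$ in the tree of sheets. In each sheet take a shortest gallery from $P$, or from the fan of the line just crossed, to $P'$, or to the fan of the next line. If one of these galleries meets a fan in more than $K$ hexagons, delete the interior of that interval, splitting the gallery in two. Repeat this as long as possible. We obtain a sequence
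\[
G_0,\ \ell_1,\ G_1,\ \dots,\ \ell_k,\ G_k
\]
of short galleries and lines, with $\ell_i\ne\ell_{i+1}$. The line $\ell_i$ touches only the last hexagon of $G_{i-1}$ and only the first hexagon of $G_i$. Let $z_i$ and $z_i'$ be the two corresponding feet. Either $d(z_i,z_i')\ge1$, or the path crosses $\ell_i$ and the two normal fields are opposite. Put $z_0=z_0'=p(P)$ and $z_{k+1}=p(P')$. If $k=0$ we are done by the Extension Lemma, so assume that $k\ge1$.

Let $1\le i\le k$. By the Extension Lemma, the segments $[z_i',z_{i+1}]$ and $[z_i,z_{i-1}']$ have length at least $r_0$, and they leave the axis of $\ell_i$ within $2\eta$ of the respective normals. So every point $z$ of that axis satisfies
\begin{equation}\label{eq-axis}
d(z,z_{i+1})\ge d(z,z_i')+d(z_i',z_{i+1})-2\ge r_0-2 .
\end{equation}
It follows that $[z_{i-1},z_{i-1}']$ subtends an angle at most $\eta$ at $z_i$. Hence $[z_i,z_{i-1}]$ leaves the axis within $3\eta$ of the normal.

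We claim that $z_{i-1}$ and $z_{i+1}$ subtend an angle at least $1/(20b)$ at $z_i$. Parametrize the axis by arclength, with $\gamma(0)=z_i$ and $\gamma(h)=z_i'$, $h\ge0$. Let $U$ be the unit field along $\gamma$ pointing to $z_{i+1}$, and let $\phi=\langle U,\gamma'\rangle$. Hessian comparison gives $\phi'\le-(1-\phi^2)$ and $|\nabla_{\gamma'}U|\le2b$.

If $h\ge1/(10b)$, then $\phi(0)\ge\tanh(h-3\eta)\ge0.09/b$. The direction to $z_{i-1}$ has component at most $3\eta$ along $\gamma'$, and the claim follows. If $h<1/(10b)$, then the path crosses $\ell_i$. Let $\xi$ be the normal field on the side of $G_{i-1}$. The function $\langle U,\xi\rangle$ is at most $-\cos2\eta$ at $h$, and its derivative is bounded by $2b+1$. So it is at most $-1/2$ at $0$, and the claim follows again.

By Lemma \ref{lem-hyp} and (\ref{eq-W}),
\[
d(p(P),p(P'))\ge\tfrac12\sum_{i=0}^kd(z_i,z_{i+1}).
\]
The graph distance from $P$ to $P'$ is at most $C\sum_i(1+d(z_i,z_i')/\tau+K|G_i|)$. By (\ref{eq-axis}) and the Extension Lemma, the $i$th term is at most a fixed multiple of $d(z_i,z_{i+1})$. This proves the theorem. \qed

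\section{Random gluing}

\subsection{Measures on pieces} Let $\Pi$ be a nonzero $\Gamma$-invariant measure on pieces, supported on finitely many orbits. We call $\Pi$ \emph{balanced} if its marginals on the four seams all equal one symmetric measure $\nu$ on $\Omega^2$, and $\sum_v\nu(u,v)$ does not depend on $u$.

A balanced measure defines a \emph{random labelling} of the sheet. Choose a hexagon, the \emph{root}, and give it any piece in the support of $\Pi$. Then work outwards. Each further hexagon receives a piece with law $\Pi$, conditioned on the labels of the seam through which it is entered.

\begin{theorem}\label{thm-measure}
There are a moderate $\kappa$ and a balanced measure $\Pi$ with the following property. Let $G=(P_0,\dots,P_k)$ be a short gallery containing the root. Then, whatever the piece at the root, $G$ fails to be good with probability at most $Cke^{-\kappa n}$.
\end{theorem}

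This theorem will be proved in Section \ref{sec-end}.

\subsection{A proof of Theorem \ref{thm-exists}} We use the lopsided local lemma in the following form (\cite{es}; see also \cite[Chapter 5]{as}). Suppose that finitely many events are the vertices of a graph. Suppose that the probability of an event does not increase when we condition on the failure of any set of other events not adjacent to it. If the probabilities of each event and its neighbours sum to at most $1/4$, then with positive probability no event occurs.

A short gallery of complexity at most $J$ has at most $D=KJ+1$ hexagons. By listing the stops on each side of the root, we see that at most $(8K+1)^{2J}$ such galleries contain it. Now $\log K$ is at most $\log n$ plus a moderate number. So the expected number of these galleries that are not good is at most
\begin{equation}\label{eq-sum}
CD(8K+1)^{2J}e^{-\kappa n}<\frac1{10D}.
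\end{equation}
Being balanced is a finite system of linear equations with integer coefficients. We may therefore replace $\Pi$ by a nearby rational solution with the same support. By continuity the expected number remains less than $1/(10D)$.

Let $N$ be large, with $N\Pi$ integral. For each orbit of pieces of weight $\varpi$, take $N\varpi$ black and $N\varpi$ white hexagons carrying that orbit. Fix a type of seam and the orbit of a pair $(u,v)$. There are $N\nu(u,v)$ black seams in this class, and there are equally many white seams to which they may be glued. Glue them by a uniformly random bijection, independently for each class. The result is a labelled surface. It is balanced because $\sum_v\nu(u,v)$ is constant.

We introduce an event for each possible cycle of at most $D$ hexagons. We also introduce one for each possible short gallery of distinct hexagons that has complexity at most $J$ and is not good. Each event prescribes the partners of certain seams. Two events are adjacent if they share a hexagon.

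The cycles through a given hexagon have total probability $O(1/N)$. For the galleries through it, the total probability tends, as $N\to\infty$, to the expected number considered in (\ref{eq-sum}). Each event involves at most $D$ hexagons, so the numerical hypothesis of the local lemma holds for large $N$.

For the other hypothesis, let an event $E$ assign a list $Y$ of white partners to certain black seams, and let $Y'$ be any other possible list. Choose a permutation of the white seams that preserves classes, is supported on $Y\cup Y'$, and takes the list $Y$ to the list $Y'$. It takes $Y'\setminus Y$ into $Y$. When we apply it to a gluing in $E$, every new pair contains a seam of a hexagon of $E$. Hence it creates no event that is not adjacent to $E$. So, conditioned on the failure of any set of such events, $Y$ is a least likely list, as required.

Thus some gluing avoids all the events. As it has no short cycles, each gallery of at most $D$ hexagons in its sheets projects to distinct hexagons. It is therefore $J$-good. \qed

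\section{The theory of lenses}\label{sec-lens}

In this section we study a random point in the intersection of two balls. We set
\[
m=\lceil1000b\rceil,\qquad R=10m,\qquad s=c_0b^{-5},\qquad t=\frac{s^2}{1000m},
\]
where $c_0$ is a small universal constant. By decreasing $c_0$ we make $b^2R^3s$ as small as we wish. In particular $b^2R^2s^3$ is much smaller than $t$. Since $n$ is large, so is $\delta$.

\subsection{Preliminary lemmas} Let $\log_z$ be the inverse of $\exp_z$. For $\zeta\in T_zX$ with $|\zeta|\le1$, put
\[
\lambda(x)=\langle\zeta,\log_zx\rangle .
\]
This function is $1$-Lipschitz. Let $U$ be the vector field obtained by parallel transport of $\zeta$ along the geodesics from $z$.

\begin{lemma}\label{lem-field}
On the ball $B(z,h)$, $h\le1/b$, the map $\log_z$ is $(1+Cb^2h^2)$-bilipschitz, and
\[
|\nabla\lambda-U|\le Cb^2h^2,\qquad|\nabla U|\le Cb^2h ,
\]
where $|\nabla U|$ is the operator norm.
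\end{lemma}

\begin{proof}
By polarization, the curvature tensor $\mathrm{Rm}$ has norm at most $Cb^2$ as a multilinear map. By the Jacobi equation, the derivative of $\exp_z$ differs from parallel transport by at most $Cb^2h^2$. This gives the first two assertions. Let $\gamma:[0,1]\to B(z,h)$ be a geodesic from $z$, and let $Y$ be a Jacobi field along it with $Y(0)=0$. Then $\nabla_{\gamma'}\nabla_YU=\mathrm{Rm}(\gamma',Y)U$. Since $|Y|$ is increasing, integration gives the last assertion.
\end{proof}

A \emph{weight} is a positive function $w$ on $X$ whose logarithm is $Cnb^2s$-Lipschitz. We use only four weights, so the constant is universal. We write $w(E)=\int_Ew\,d\vol$. A weight changes by a factor of at most $2$ over distance $10\delta$. Given $a,a'\in X$, we call
\[
L_r=B(a,r)\cap B(a',r)
\]
a \emph{lens}. We allow $a=a'$.

\begin{lemma}[Growth Lemma]\label{lem-growth}
Let $w$ be a weight, and let $0.99s\le r\le r'\le1.01s$.
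\begin{enumerate}
\item We have $w(L_{r'})\ge e^{cn(r'-r)/s}w(L_r)$.
\item If $d(a,a')\le1.8s$, then $w(L_{r'})\le e^{Cn(r'-r)/s}w(L_r)$.
\item The function $x\mapsto w(B(x,s))$ is a weight.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $o$ be the midpoint of $[a,a']$. By convexity $L_r\subset B(o,r)$. So the geodesic dilation from $o$ by the factor $r'/r$ takes $L_r$ into $L_{r'}$. It multiplies volume by at least $(r'/r)^n$.

In case (2), contract towards $o$ by the factor $1-h$, where $h=12(r'-r)/s$. By convexity, the image of $L_{r'}$ is within $(1-h)r'+0.9hs\le r$ of both $a$ and $a'$. By volume comparison the Jacobian is at least $(1-h)^{2n}$. Both maps change $w$ by a factor of at most $e^{Cnb^2s(r'-r)}$. This proves (1) and (2).

For (3), let $h=d(x,x')\le s$. Take the field $U$ based at $x$, with $\zeta$ the unit vector pointing to $x'$. Its time $h$ flow takes $x$ to $x'$, and takes $B(x,s)$ into $B(x',se^{Cb^2sh})$. It changes $w\,d\vol$ by a factor of at most $e^{Cnb^2sh}$. Now apply (2).
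\end{proof}

\subsection{The Lens Lemma}

\begin{definition}
A random point $x\in X$ is spread over $(a,a')$ if, for some weight $w$ and some $r\in[s,s+2\delta]$, every Borel set $E$ satisfies
\[
\mathbb P(x\in E)\le C\,\frac{w(\Ne_\delta(E)\cap L_r)}{w(L_r)} .
\]
\end{definition}

\begin{lemma}[Lens Lemma]\label{lem-lens}
There is a moderate $\kappa$ with the following property. Let $x$ be spread over $(a,a')$, where $a,a'\in B(z,Rs)$, and let $\zeta$ and $\lambda$ be as above. Then each of the following holds with probability at least $1-e^{-\kappa n}$.
\begin{enumerate}
\item $\lambda(x)\ge\min(\lambda(a),\lambda(a'))-2t$.
\item If $d(a,a')\le1.8s$, then $d(z,x)^2$ is within $s^2/100$ of
\[
s^2+\tfrac12\big(d(z,a)^2+d(z,a')^2-d(a,a')^2\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) we may assume that $|\zeta|=1$. As $\delta\le t$, it is enough to bound $w(E)/w(L_r)$, where $E$ is the subset of $L_r$ on which $\lambda<\min(\lambda(a),\lambda(a'))-t$. Move $E$ by the flow of $U$ for time $t/4$. Integrating Lemma \ref{lem-field} along $[x,a]$, we find that throughout this motion
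\[
\langle U(x),\log_xa\rangle\ge\lambda(a)-\lambda(x)-Cb^2R^2s^3\ge t/2 .
\]
So $d(a,x)^2$ decreases by at least $t^2/4$, and the same holds for $a'$. The image of $E$ therefore lies in the lens of radius $r-t^2/(10s)$. The flow changes $w\,d\vol$ by a factor of at most $e^{Cnb^2Rst}$. By the Growth Lemma,
\[
\frac{w(E)}{w(L_r)}\le\exp\Big(Cnb^2Rst-\frac{cnt^2}{s^2}\Big)\le\exp\Big(-\frac{cnt^2}{2s^2}\Big).
\]

For (2), use normal coordinates at the midpoint $o$ of $[a,a']$. Put $h=d(a,a')/2$, and let $B$ be the Euclidean ball of radius $\sqrt{r^2-h^2}$ about the origin. Since $\log_o$ is $1$-Lipschitz, $L_r\subset B$. On the other hand, $L_r$ contains the Euclidean lens of radius $r(1-Cb^2s^2)$. That lens contains a double cone of height at least $s/20$ over its equatorial disc. So its volume is at least $cn^{-1}e^{-Cnb^2s^2}$ times that of $B$. The density of $w\,d\vol$ varies on $B$ by a factor of at most $e^{Cnb^2s^2}$. Hence the normalized measure on $L_r$ is at most $Cne^{Cnb^2s^2}$ times the uniform probability measure on $B$.

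Outside a subset of $B$ of uniform measure $Ce^{-cn/R^2}$, the number $|x|^2$ is within $s^2/1000$ of $r^2-h^2$, and $|\langle x,z\rangle|\le s^2/1000$. Since $b^2s^2R^2$ is small, this subset has exponentially small measure in $L_r$ as well. For the remaining points, $|z-x|^2$ is within $3s^2/1000$ of
\[
|z|^2+r^2-h^2=r^2+\tfrac12\big(|z-a|^2+|z-a'|^2-|a-a'|^2\big).
\]
Returning to the metric of $X$, and allowing for $\delta$, costs at most $Cb^2R^4s^4+CRs\delta\le s^2/1000$. We may take $\kappa=ct^2/s^2$.
\end{proof}

From now on we write $\epsilon=e^{-\kappa n}$.

\section{A balanced measure on pieces}

\subsection{Preliminary lemmas} Let $V$ be the volume of the Euclidean $n$-ball of radius $s$. We say that a label $\omega$ \emph{faces away} from a point $x$ if
\[
d(x,z(\omega))\ge d(x,p(\omega))+W-3 .
\]

Let $d(a,a')\le1.8s$. Consider a set of labels that contains all labels with position in $L_{s-\delta}$, and only labels with position in $L_{s+\delta}$. Give it the probability measure proportional to $w(p(\omega))$, for a weight $w$. A random label is \emph{spread} over $(a,a')$ if its law is at most $C$ times such a measure.

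\begin{lemma}\label{lem-spread}
Let $\omega$ be spread over $(a,a')$. Then so is the point $p(\omega)$. Each value of $\omega$ has probability at most $e^{Cn}\mu/V$. For any given $x\in X$, the label $\omega$ faces away from $x$ with probability at least $1-\epsilon$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem-labels}(3) and the Growth Lemma, the normalizing sum $\mu\sum w(p(\omega))$ is at least $\frac12w(L_{s-2\delta})\ge c\,w(L)$, where $L=L_{s+2\delta}$. For the same reason, every Borel set $E\subset T^1X$ satisfies
\begin{equation}\label{eq-spread}
\mathbb P(\iota(\omega)\in E)\le\frac{C}{w(L)}\int_{\Ne_\delta(E)\cap T^1L}w\,d\Lambda .
\end{equation}
This gives the first assertion. The second holds because $L$ contains a ball of radius $s/10$, and $w$ varies on $L$ by a factor of at most $e^n$.

If $d(x,a)\le1$, then $\omega$ faces away from $x$ by the triangle inequality. Otherwise the unit field pointing to $x$ is $Cb$-Lipschitz near $L$. By Lemma \ref{lem-hyp}(1), $\omega$ faces away from $x$ unless $\iota(\omega)$ makes an angle less than $\pi/3$ with this field. Vectors within $\delta$ of such a vector make an angle less than $2\pi/5$ with it, and these fill at most a fraction $e^{-cn}$ of each fibre. Apply (\ref{eq-spread}).
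\end{proof}

Two labels \emph{conflict} if their feet are less than $2W-4$ apart. If their positions are at most $1$ apart and one faces away from the foot of the other, then they do not conflict. The next lemma lets us remove conflicts without changing marginals.

\begin{lemma}[Coupling Lemma]
Let $\pi$ and $\pi'$ be probability measures, and let $E$ be a subset of the product space all of whose sections, in both directions, have measure at most $1/10$. Then $\pi$ and $\pi'$ have a canonical coupling whose density with respect to $\pi\times\pi'$ is $0$ on $E$ and lies in $[1/2,2]$ elsewhere. It is symmetric if $\pi=\pi'$ and $E$ is symmetric.
\end{lemma}

\begin{proof}
Distribute $(x,x')$ by the restriction of $\pi\times\pi'$ to $E$. Then choose $(y,y')$ by $\pi\times\pi'$, conditioned on none of $(x,y')$, $(y,x')$, $(y,y')$ lying in $E$. This condition has probability at least $7/10$. So the distribution of each of these three pairs has density at most $1/7$. From $\pi\times\pi'$ subtract the distributions of $(x,x')$ and $(y,y')$, and add those of $(x,y')$ and $(y,x')$.
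\end{proof}

We refer to this as the coupling that \emph{avoids} $E$.

\subsection{The measure on seams} Let $Z(x)=\vol B(x,s)$. For a label $\omega$ and a point $y$, put $q(\omega,y)=1/Z(p(\omega))$ if $d(p(\omega),y)<s$, and $q(\omega,y)=0$ otherwise. Define
\[
Y(y)=\mu\sum_\omega q(\omega,y),\qquad q^*(y,\omega)=\frac{\mu\,q(\omega,y)}{Y(y)} .
\]
By the Growth Lemma, $Z$ and $Y_0(y)=\int_{B(y,s)}Z^{-1}$ are weights, and $Y$ is within a universal factor of $Y_0$. The weights that we use are $1$, $Z^{-1}$, $Z^{-2}$ and $Y_0^{-1}$.

The probability measure $q^*(y,\cdot)$ is spread over $(y,y)$. By Lemma \ref{lem-spread} we may couple it with itself, avoiding conflicts. Let $\theta_y$ be the density of this coupling, and put
\begin{equation}\label{eq-nu}
\nu(u,v)=\mu^2\int\frac{q(u,y)\,q(v,y)\,\theta_y(u,v)}{Y(y)}\,d\vol(y).
\end{equation}
Then $\nu$ is symmetric. It is obtained by giving $u$ the mass $\mu$, choosing $y$ by $q(u,\cdot)$, and choosing $v$ by the probability measure
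\[
\pi_{u,y}(v)=q^*(y,v)\,\theta_y(u,v).
\]
In particular $\sum_v\nu(u,v)=\mu$.

\subsection{The measure on pieces} Give each label $u$ the mass $\mu$, and make three choices.
\begin{enumerate}
\item Choose $(y,y')$ by the coupling of $q(u,\cdot)$ and $q(u^+,\cdot)$ that avoids $d(y,y')>3s/2$.
\item Choose $(v,v')$ by the coupling of $\pi_{u,y}$ and $\pi_{u^+,y'}$ that avoids conflicts.
\item Let $\pi$ be the conditional law of $u$ given $(v,y,y',v')$. Choose $\tilde u$ so that, given these data, $(u,\tilde u)$ is the coupling of $\pi$ with itself that avoids conflicts.
\end{enumerate}
Let $\Pi$ be the resulting measure on $(u,v,v',\tilde u)$.

The Coupling Lemma applies in step (1) by part (2) of the Lens Lemma, and in step (2) by Lemma \ref{lem-spread}. For step (3), consider first the law proportional to $q(u,y)q(u^+,y')$. Under it both $u$ and $u^+$ are spread over $(y,y')$. So the probability that $u$ conflicts with $v$, or $u^+$ with $v'$, is at most $2\epsilon$. We obtain $\pi$ by deleting these labels, multiplying by four densities in $[1/2,2]$, and normalizing. Hence $\pi$ is spread over $(y,y')$, and the Coupling Lemma applies.

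The six positions of a piece lie within $s$ of $y$ or $y'$, so together with $y$ and $y'$ they form a set of diameter at most $4s$. The construction is $\Gamma$-invariant and symmetric in $u$ and $\tilde u$. The pair $(u,v)$ has distribution $\nu$. So does $(u^+,v')$, because the shift is a bijection. Thus $\Pi$ is balanced. Moreover, since conflicts were avoided,
\begin{equation}\label{eq-feet}
d(z(P,\ell),z(P,\ell'))\ge2W-5
\end{equation}
for any two different lines touching a hexagon $P$ whose piece is in the support of $\Pi$.

\begin{lemma}[Sampling Lemma]
Condition on the labels $(u,v)$ of the seam $\mathrm I$, and reveal $y$, $y'$, $v'$, $\tilde u$ in this order. Given everything before it, each is spread, respectively over
\[
(p(u),p(v)),\qquad(p(u^+),p(u^+)),\qquad(y',y'),\qquad(y,y').
\]
The corresponding statements hold for the other three seams.
\end{lemma}

\begin{proof}
By (\ref{eq-nu}), the density of $y$ on its lens is comparable to a multiple of $Y_0^{-1}$. The other three laws are at most $2q(u^+,\cdot)$, $4q^*(y',\cdot)$ and $2\pi$. For the other seams, exchange $u$ with $\tilde u$, or $(u,y,v)$ with $(u^+,y',v')$, or both.
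\end{proof}

We use this $\Pi$ for the random labelling. When a hexagon is entered through a seam, the two corners that do not meet that seam lie on lines that have not been seen before. We call these corners \emph{new}. Their labels are spread, given all earlier choices.

\section{The Contraction Theorem}

\subsection{One step} We apply functions on $X$ to labels by way of their positions. A seam $(u,v)$ is \emph{tight} if $d(u,v)^2\le3.1s^2$. Given $z\in X$, let $\lambda$ be as in Section \ref{sec-lens}, and put $\Phi(x)=d(z,x)^2/s^2$.

\begin{lemma}[Step Lemma]
Let a hexagon be entered through a seam $\sigma$ whose endpoints are within $(R-4)s$ of $z$. With probability at least $1-C\epsilon$ the following hold.
\begin{enumerate}
\item The other three seams are tight.
\item At every vertex, $\lambda\ge\min_\sigma\lambda-5t$.
\item If $\sigma$ is tight, then $\Phi\ge\min_\sigma\Phi+1/20$ at the vertices of both new corners.
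\item Let $u$ be the endpoint of $\sigma$ that lies on a rim, and let $\sigma'$ be the seam at the other end of that rim. Then $\lambda\ge\lambda(u)-5t$ at both ends of $\sigma'$, and $\Phi\ge1$ at its new end.
\end{enumerate}
\end{lemma}

\begin{proof}
We treat $\sigma=\mathrm I$, the other cases being the same. We apply the Lens Lemma a bounded number of times, in the order given by the Sampling Lemma. Its first part gives (2) and the assertion about $\lambda$ in (4), where $\sigma'=(u^+,v')$.

For the rest, measure distances in units of $s$. The second part of the Lens Lemma gives $\Phi(y')\ge\Phi(u)+0.98$ and $\Phi(v')\ge\Phi(u)+1.9$. This completes (4). Let $\Phi_0=\min_\sigma\Phi$. If $\sigma$ is tight, then $\Phi(y)\ge\Phi_0-0.56$. As $d(y,y')^2\le2.25$, we get
\[
\Phi(\tilde u)\ge0.99+\tfrac12\big(\Phi(y)+\Phi(y')-2.25\big)\ge\Phi_0+0.07 .
\]
Passing to $\tilde u^+$ changes $\Phi$ by at most $3R/n$, so (3) follows.

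For (1), we use points already revealed in the role of $z$. We have $d(u^+,v')^2\le2.01$. Next, $d(y,v')^2\le d(y,y')^2+1.01$, which gives $d(\tilde u,v')^2\le2.02$. Finally, $d(v,y')^2\le d(v,u)^2+1.02$ and $d(y,y')^2\ge d(y,u)^2+0.98$. With the triangle inequality these give
\begin{align*}
d(\tilde u,v)^2&\le1.03+\tfrac12\big(d(v,y)^2+d(v,u)^2-d(y,u)^2\big)\\
&\le1.03+d(v,y)\,d(v,u)\le3.03 .\qedhere
\end{align*}
\end{proof}

\subsection{The operator of a gallery} Let $G=(P_0,\dots,P_k)$ with $k\ge1$, and let $\sigma_i$ be the seam between $P_{i-1}$ and $P_i$. When the root is $P_0$, the labels of $\sigma_1,\dots,\sigma_k$ form a Markov chain. Define
\[
(T_G\psi)(\sigma_1)=\mathbb E\big[\psi(\sigma_k)\mid\sigma_1\big].
\]
This is a product of one operator for each interior hexagon. Since every seam marginal of $\Pi$ is $\nu$, each factor has norm at most $1$ on $\ell^2(\Omega^2,\nu)$. The adjoint of $T_G$ is the operator of the reversed gallery.

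\begin{theorem}[Contraction Theorem]
Let $j_0=2m+2$ and $\kappa_1=\kappa s^2/200$. If $|G|\ge j_0$, then $\|T_G\|\le e^{-\kappa_1n}$.
\end{theorem}

\begin{proof}
Call an interior hexagon a \emph{break} about the line $\ell$ if $G$ enters and leaves it at the two ends of a rim lying on $\ell$. We claim that $G$ has a subgallery of one of the following kinds.
\begin{enumerate}
\item[(a)] It has $m$ interior hexagons, none of which is a break.
\item[(b)] It has at most $m+1$ interior hexagons. The first and last are breaks about different lines $\ell$ and $\ell'$, and there are no other breaks.
\end{enumerate}
If there is none of the first kind, then every stretch without breaks has fewer than $m$ interior hexagons. If there is also none of the second kind, then all breaks are about one line. Then $|G|\le2m+1$, a contradiction. This proves the claim, and we may assume that $G$ itself is of one of the two kinds.

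Fix $o\in X$ and let $f=\cosh d(o,\cdot)$. By comparison, $|\nabla f|\le f$, and the eigenvalues of $\Hess f$ lie between $f$ and $bf$. In case (a), let $F_0$ and $F_1$ be the minima of $f$ over the endpoints of the first and of the last seam. In case (b), let $F_0$ be the value of $f$ at the endpoint of the first seam on $\ell$, and $F_1$ its value at the endpoint of the last seam on $\ell'$. We show that, whatever the labels of the first seam,
\begin{equation}\label{eq-gain}
\mathbb P\big(F_1\ge(1+s^2/100)F_0\big)\ge1-Cm\epsilon .
\end{equation}

Let $z$ be the position of an endpoint of $\sigma_1$, chosen on $\ell$ in case (b). Take $\zeta=\nabla f(z)/f(z)$. All seams lie within $(R-4)s$ of $z$, and we may assume that the conclusions of the Step Lemma hold at every step. In particular $\sigma_2,\dots,\sigma_k$ are tight. The total loss in $\lambda$ is at most $5(m+1)t\le s^2/100$.

For $h=d(z,x)\le Rs$, the lower Hessian bound gives
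\begin{equation}\label{eq-lower}
\frac{f(x)}{f(z)}\ge\cosh h+\lambda(x)\frac{\sinh h}{h}\ge1+\lambda(x)+\frac{s^2\Phi(x)}2-\frac{s^2}{1000}.
\end{equation}
For $h\le2s$, the upper bound gives $f(x)/f(z)\le1+\lambda(x)+3bs^2$.

In case (a), each endpoint of $\sigma_{i+1}$ either is new or is retained from $\sigma_i$ at a vertex corner. Rims and vertex corners alternate along a line, so no endpoint is retained twice in succession. From $\sigma_2$ on, the minimum of $\Phi$ therefore never decreases, and it grows by $1/20$ every two steps. On the last seam it is at least $m/50\ge20b$. With $\lambda_0=\min_{\sigma_1}\lambda\in[-2s,0]$, we obtain
\[
F_0\le f(z)(1+\lambda_0+3bs^2),\qquad F_1\ge f(z)(1+\lambda_0+9bs^2).
\]
This gives (\ref{eq-gain}).

In case (b), part (4) of the Step Lemma gives $\lambda\ge-5t$ on $\sigma_2$. Hence $\lambda\ge-s^2/100$ on the last seam. The line $\ell'$ first appears either at the new end of $\sigma_2$, or at a new corner of a hexagon entered through a tight seam. So $\Phi\ge1/20$ there. Its label is shifted only once afterwards, at the last break, and then $\Phi\ge0.049$. Now (\ref{eq-lower}) gives (\ref{eq-gain}).

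In every outcome $F_1\ge e^{-Rs}F_0$, and $Rs\le1/4$. Therefore
\[
\mathbb E\big[(F_1/F_0)^{-\kappa n}\big]\le(1+s^2/100)^{-\kappa n}+Cme^{-3\kappa n/4}\le e^{-\kappa_1n}.
\]
The reversed gallery is of the same kind, with $F_0$ and $F_1$ exchanged. So the positive functions $\psi_i=F_i^{-\kappa n}$ satisfy
\[
T_G\psi_1\le e^{-\kappa_1n}\psi_0,\qquad T_G^*\psi_0\le e^{-\kappa_1n}\psi_1 .
\]
The Schur test completes the proof.
\end{proof}

\section{The Endgame}\label{sec-end}

We first turn the bound on norms into a bound on distances that holds for every piece at the root. We then verify (G1) and (G2).

\subsection{The Escape Lemma}

\begin{lemma}[Escape Lemma]
There are moderate $\beta\le1$ and $J_0\ge2$, independent of $W$, with the following property. Let $G=(P_0,\dots,P_k)$ start at the root, and let $j=|G|\ge J_0$. Then for every $x\in X$,
\[
\mathbb P\big(d(x,p(P_k))<\beta j\big)\le C\epsilon .
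\]
\end{lemma}

\begin{proof}
Let $\sigma$ be the seam through which $G$ leaves the stop $Q_1$. By the Step Lemma, it is tight except with probability $C\epsilon$. Neither of its two lines touches the root. So its labels are fixed shifts of the labels of two new corners. By Lemma \ref{lem-spread}, any given pair $(u,v)$ occurs with probability at most $e^{Cn}\mu^2/V^2$.

If $(u,v)$ is tight and $\nu(u,v)>0$, then the integral (\ref{eq-nu}) runs over a lens containing a ball of radius $s/10$. Since $V\le Z\le e^nV$ and $Y\le Ce^n$, we get $\nu(u,v)\ge e^{-Cn}\mu^2/V$. Let $\psi$ be the density with respect to $\nu$ of the law of $\sigma$, restricted to tight seams. Then $\psi\le e^{Cn}/V$ and $\|\psi\|_1\le1$, so $\|\psi\|_2^2\le e^{Cn}/V$.

Let $E$ be the set of pairs whose first label has position in $B(x,\beta j+1)$. By Lemma \ref{lem-labels}(3) and volume comparison,
\[
\nu(E)\le\vol B(x,\beta j+2)\le Vs^{-n}e^{nb(\beta j+2)} .
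\]
Let $T$ be the operator of the gallery from $Q_1$ to $P_k$. Cut this gallery at every $j_0$th stop, and apply the Contraction Theorem to each complete part. Apart from the term $C\epsilon$, the probability in question is at most
\[
\langle\psi,T\mathbf 1_E\rangle\le\exp\Big[n\Big(C+\tfrac12\log\tfrac1s+\tfrac12b(\beta j+2)-\kappa_1\Big\lfloor\frac{j-1}{j_0}\Big\rfloor\Big)\Big].
\]
Take $\beta=\kappa_1/(bj_0)$. The right side is then at most $e^{-n}$ for all $j$ beyond a moderate $J_0$.
\end{proof}

\subsection{A proof of Theorem \ref{thm-measure}} The root cuts $G$ into two parts, which are labelled independently. One of them has complexity at least $|G|/2$. We label the other part first, and apply the Escape Lemma with $x$ at its far end. This proves (G1), except with probability $C\epsilon$.

For (G2) there are boundedly many choices of $\ell$ and $x$. Fix one, and put $z=z(P_0,\ell)$.

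Suppose first that $P_0$ is not the root. Label it last, so that $x$ is already known. Its corner on $\ell$ is new, so its label faces away from $x$ except with probability $\epsilon$. Then $(p(P_0,\ell)|x)_z\ge W-2$, and (G2) follows from Lemma \ref{lem-hyp}(2).

Now suppose that $P_0$ is the root, so that $z$ is fixed. For $P\in G$, let $i(P)$ be the complexity of the gallery from $P_0$ to $P$. Except with probability $Ck\epsilon$, the labels of all new corners in $G$ face away from $z$, and
\begin{equation}\label{eq-far}
d(z,p(P))\ge\beta\,i(P)\qquad\text{whenever }i(P)\ge J_0 .
\end{equation}
We show that these conditions imply (G2). They are vacuous when $k=0$.

Let $\ell'\ne\ell$ be a line touching $G$, and let $P'$ be the first hexagon of $G$ that it touches. Let $B(\ell')$ be the closed ball of radius $W+4$ about $z(P',\ell')$. Since $G$ is short, this ball contains $z(P,\ell')$ and all six positions of $P$, for every $P\in G$ touching $\ell'$. We have
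\begin{equation}\label{eq-ball}
d(z,B(\ell'))\ge
\begin{cases}
W-9&\text{if }P'=P_0,\\
d(z,p(P'))-8&\text{if }P'\ne P_0.
\end{cases}
\end{equation}
The first case follows from (\ref{eq-feet}), and the second holds because the new label faces away from $z$.

Every $P\ne P_0$ lies in the fan of a line $\ell'\ne\ell$ with $i(P')<i(P)$. So induction and (\ref{eq-ball}) give $d(z,p(P))\ge W-1-8i(P)$. We use this when $i(P)\le W/20$, and (\ref{eq-far}) otherwise. It follows that
\begin{equation}\label{eq-all}
d(z,p(P))\ge\beta(W+i(P))/30\qquad\text{for all }P\in G.
\end{equation}

Let $j=|G|$. For $1\le i\le j$, let $\ell_i$ be a line whose fan contains $Q_{i-1}$ and $Q_i$. Let $\ell_{j+1}\ne\ell$ be a line touching $P_k$, namely the line that defines $x$ if $x$ is a foot. The first hexagon $P'$ touching $\ell_i$ shares a fan with $Q_{i-1}$, so $i(P')\ge i-2$. By (\ref{eq-ball}) and (\ref{eq-all}),
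\[
d(z,B(\ell_i))\ge\beta(W+i)/30-9 .
\]
The broken geodesic with vertices
\[
p(P_0,\ell),\ p(Q_1),\ \dots,\ p(Q_j),\ x
\]
has its $i$th segment in the convex set $B(\ell_i)$. By Lemma \ref{lem-hyp}(2) and (\ref{eq-W}), it subtends a total angle at most $\eta$ at $z$, and it stays at distance at least $r_0$ from $z$. Its first vertex lies in the direction $\xi(P_0,\ell)$. This proves (G2), and completes the proof of Theorem \ref{thm-measure}, and hence of Theorem \ref{thm-main}. \qed

\begin{thebibliography}{99}

\bibitem{as} N. Alon and J. Spencer, \emph{The Probabilistic Method}, 4th ed., Wiley, 2016.

\bibitem{bc} M. Baker and D. Cooper, A combination theorem for convex hyperbolic manifolds, with applications to surfaces in 3-manifolds, J. Topol. 1 (2008), 603--642.

\bibitem{bowen} L. Bowen, Weak forms of the Ehrenpreis conjecture and the surface subgroup conjecture, arXiv:math/0411662.

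\bibitem{cai} Y. Cai, A note on surfaces with large systoles, arXiv:2608.26660.

\bibitem{cw} D. Calegari and A. Walker, Random groups contain surface subgroups, J. Amer. Math. Soc. 28 (2015), 383--419.

\bibitem{es} P. Erd\H{o}s and J. Spencer, Lopsided Lov\'asz local lemma and Latin transversals, Discrete Appl. Math. 30 (1991), 151--154.

\bibitem{gs} S. Gou\"ezel and V. Shchur, A corrected quantitative version of the Morse lemma, J. Funct. Anal. 277 (2019), 1258--1268.

\bibitem{gt} M. Gromov and W. Thurston, Pinching constants for hyperbolic manifolds, Invent. Math. 89 (1987), 1--12.

\bibitem{ham} U. Hamenst\"adt, Incompressible surfaces in rank one locally symmetric spaces, Geom. Funct. Anal. 25 (2015), 815--859.

\bibitem{klm} J. Kahn, F. Labourie and S. Mozes, Surface groups in uniform lattices of some semi-simple groups, Acta Math. 232 (2024), 79--220.

\bibitem{km1} J. Kahn and V. Markovic, Immersing almost geodesic surfaces in a closed hyperbolic three manifold, Ann. of Math. 175 (2012), 1127--1190.

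\bibitem{km2} J. Kahn and V. Markovic, The good pants homology and the Ehrenpreis conjecture, Ann. of Math. 182 (2015), 1--72.

\bibitem{kr} J. Kahn and Z. Rao, Surface subgroups for cocompact lattices of isometries of $\mathbb H^{2n}$, J. Topol. 19 (2026), e70089.

\bibitem{kw} J. Kahn and A. Wright, Nearly Fuchsian surface subgroups of finite covolume Kleinian groups, Duke Math. J. 170 (2021), 503--573.

\bibitem{ls} L. Lu and L. Sz\'ekely, Using Lov\'asz local lemma in the space of random injections, Electron. J. Combin. 14 (2007), R63.

\bibitem{ly} Q. Luo and C. Yu, Genus two surface subgroups in uniform lattices of $\mathrm{PSL}_n(\mathbb R)$, arXiv:2612.11594.

\bibitem{sigmund} K. Sigmund, On the space of invariant measures for hyperbolic flows, Amer. J. Math. 94 (1972), 31--37.

\bibitem{strassen} V. Strassen, The existence of probability measures with given marginals, Ann. Math. Statist. 36 (1965), 423--439.

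\bibitem{wilton} H. Wilton, Essential surfaces in graph pairs, J. Amer. Math. Soc. 31 (2018), 893--919.

\end{thebibliography}

\end{document}
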